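\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\divo}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\V}{\mathcal V}
\newcommand{\vecb}{\vec b}

\title[The stiff pressure limit with inertia]{The stiff pressure limit with inertia:\\ smooth convergence of physical vacuum flows to water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
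We consider the Euler equations with pressure $\rho^m$, a drift, a source and friction, for a gas surrounded by vacuum. The porous medium equation with a drift is the case of zero inertia. As $m\to\infty$ the sound speed tends to infinity inside the gas but remains zero on the free boundary. We show that, nevertheless, every smooth incompressible free boundary flow with positive, nondegenerate pressure is the $C^k$ limit of classical compressible flows on its whole time interval, with the optimal rate $1/m$ and an expansion to any order. Well-prepared data have a lifespan that is uniform in $m$. The results hold in all dimensions $n\ge2$, allow vorticity, and cover every value of the inertia, from water waves to the Hele-Shaw problem.
\end{abstract}

\maketitle

\section{Introduction}

Let the density $\rho_m(x,t)$ and the velocity $u_m(x,t)$ solve
\begin{equation}\label{euler}
\rho_t+\divo(\rho u)=f\rho,\qquad
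\rho\big(\delta D_tu+(1-\delta)u\big)+\nabla(\rho^m)=\rho\,\vecb
\quad\hbox{ in } D\times(0,T),
\end{equation}
where $D_t=\partial_t+u\cdot\nabla$, $m>1$, and the drift $\vecb(x,t)$ and the source $f(x,t)$ are smooth. The container $D$ is $\R^n$ or $\mathbb T^{n-1}\times(0,\infty)$, with $n\geq2$. We impose $u_n=0$ on the bottom $\Sigma:=\partial D$, which is empty in the first case. The parameter $\delta\in[0,1]$ weighs inertia against friction. For $\delta=1$ and $f=0$, \eqref{euler} is the isentropic Euler system in the force field $\vecb$. For $\delta=0$ it reduces to
\begin{equation}\label{pme}
\rho_t-\Delta(\rho^m)+\divo(\rho\vecb)=f\rho,
\end{equation}
whose limit as $m\to\infty$ was identified by Kim, Po\v z\'ar and Woodhouse \cite{KPW}.

\medskip

In terms of the pressure variable $p=\frac m{m-1}\rho^{m-1}$ and the small parameter $\e:=\frac1{m-1}$, a flow that occupies a bounded domain $\Omega_t$ with free boundary $\Gamma_t$ satisfies
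\begin{equation}\label{fbp}
\left\{\begin{aligned}
\delta D_tu+(1-\delta)u+\nabla p&=\vecb&&\text{ in }\Omega_t,\\
\e D_tp+p(\divo u-f)&=0&&\text{ in }\Omega_t,\\
p=0,\quad V&=u\cdot\nu&&\text{ on }\Gamma_t.
\end{aligned}\right.
\end{equation}
Here $V$ is the velocity of $\Gamma_t$ in the direction of the outer normal $\nu$. At $\e=0$ the density is $\chi_{\Omega_t}$ and the second equation becomes $\divo u=f$. We call this the \emph{limit problem}. For $\delta=0$ it is the Hele-Shaw problem of \cite{KPW} with zero external density. For $\delta=1$ and $f=0$ it is the incompressible free boundary Euler system, and $\vecb=-e_n$ gives gravity water waves.

\medskip

We ask whether the free boundary of the compressible flow stays regular, for a time independent of $m$, and converges together with its derivatives. Once inertia is present there is no comparison principle, $L^1$ contraction or smoothing effect, and solutions may form shocks. The sound speed $\sqrt{(m-1)p}$ is singular in two opposite ways: it tends to infinity in the interior, and it vanishes on $\Gamma_t$.

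\medskip

Throughout the paper we fix $\delta_\infty\in[0,1]$ and a solution $(\Omega_t,u_\infty,p_\infty)$ of the limit problem with $\delta=\delta_\infty$ on $[0,T]$, smooth up to the boundary. The domain $\Omega_t$ is smooth, bounded and connected, and $\partial\Omega_t$ is the disjoint union of $\Gamma_t$ and $\Sigma$. Our only structural assumption is
\begin{equation}\label{taylor}
p_\infty>0\ \hbox{ in }\cl\Omega_t\setminus\Gamma_t,\qquad \nabla p_\infty\neq0\ \hbox{ on }\Gamma_t,\qquad 0\le t\le T.
\end{equation}
Taking the divergence of the first equation in \eqref{fbp}, we find
\[
-\Delta p_\infty=F:=\delta_\infty\big(\tr(\nabla u_\infty)^2+D_tf\big)+(1-\delta_\infty)f-\divo\vecb,\qquad \partial_np_\infty=b_n\ \hbox{ on }\Sigma .
\]
By Hopf's lemma, \eqref{taylor} holds if at each time $F\ge0$, $b_n\le0$ on $\Sigma$, and one of the two is not identically zero. This covers the assumption $f-\divo\vecb>0$ of \cite{KPW} in $\R^n$. It also covers every smooth irrotational periodic gravity wave over a flat bottom, whatever its amplitude, including waves that overturn.

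\medskip

Flows on different domains will be compared in Lagrangian coordinates. Let $\Omega:=\Omega_0$, $\Gamma:=\Gamma_0$, $Q:=\cl\Omega\times[0,T]$ and $h:=p_\infty(\cdot,0)$. We describe a flow by a pair $U=(\eta,q)$ on $Q$. It occupies $\eta(\Omega,t)$, and
\begin{equation}\label{lagr}
u\circ\eta=\eta_t,\qquad p\circ\eta=he^{q}.
\end{equation}
By \eqref{taylor} the limit flow corresponds to a smooth pair $U_\infty$ with $\eta_\infty(\cdot,0)=\mathrm{id}$. For finite $m$, boundedness of $q$ says that $p$ is comparable to the distance to the free boundary. This is the \emph{physical vacuum} condition.

\medskip

Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{taylor}, and let $k\geq3$ and $N\geq1$ be integers. There are constants $m_0$, $K$ and $C$, depending only on $k$, $N$, $\vecb$, $f$ and the limit flow, such that the following holds.
\begin{itemize}
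\item[(a)] (Corollary~\ref{co:rate}) If $m\geq m_0$, $\delta\in[0,1]$ and $|\delta-\delta_\infty|\le 1/m_0$, then \eqref{euler} has a classical physical vacuum solution $U_m$ on all of $[0,T]$ with
\[
\|U_m-U_\infty\|_{C^k(Q)}+\sup_{0\le t\le T}\|\rho_m(\cdot,t)-\chi_{\Omega_t}\|_{L^1}\leq C\Big(\frac1m+|\delta-\delta_\infty|\Big).
\]
In particular the free boundaries and the pressures converge in $C^k$ at this rate.\\

\item[(b)] (Corollary~\ref{co:expansion}) If $\delta=\delta_\infty$, these solutions can be chosen so that
\[
\Big\|U_m-U_\infty-\sum_{j=1}^N\frac{Z_j}{(m-1)^j}\Big\|_{C^k(Q)}\le \frac C{m^{N+1}},
\]
with $Z_1,\dots,Z_N\in C^k(Q)$ independent of $m$.\\

\item[(c)] (Corollary~\ref{co:cauchy}) Let $\delta=\delta_\infty$, and take any sequence of initial data that is well prepared to order $K$ (Definition~\ref{def:prepared}). For large $m$ there is a classical solution $U_m$ with these data on all of $[0,T]$, and $U_m\to U_\infty$ in $C^k(Q)$.\\

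\item[(d)] (Corollary~\ref{co:rate}) Unless $D_tp_\infty\equiv0$, no sequence of classical solutions satisfies $\|U_m-U_\infty\|_{C^2(Q)}=o(1/m)$.
\end{itemize}
\end{theorem}

Well-prepared data are understood in the usual sense: they converge, and finitely many of their initial time derivatives are bounded uniformly in $m$. Part (a), with a larger $k$, shows that such data always exist. Neither $T$ nor the limit flow is required to be small. Some sign condition on the pressure is necessary, because $p_m\ge0$. For instance, a rigidly rotating disk solves the limit problem with $\delta=1$, $\vecb=0$, $f=0$, but its pressure is negative and it is not such a limit.

\subsection*{Literature}
For $\delta=0$ the limit $m\to\infty$ has been studied extensively. See \cite{CF} for the porous medium equation, \cite{PQV} for a source, \cite{KPW,DS} for a drift, \cite{DDP} for rates in a weak norm, and \cite{TZ} for convergence of the free boundaries in the Hausdorff distance. These results allow rough data and changes of topology, which Theorem~\ref{main} does not, but they depend on the parabolic structure of \eqref{pme}.

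\medskip

With inertia and viscosity, the limit was obtained for weak solutions by Lions and Masmoudi \cite{LM}; see also \cite{PZ}. The inviscid model with a density constraint appears in \cite{BBCR} and was studied numerically in \cite{DHN}. It was derived from stiff pressure laws in one space dimension in \cite{BP,ABP}.

\medskip

The two sides of our limit have separate well-posedness theories. For incompressible flow we refer to \cite{Wu,La,Li}, and to \cite{Eb} for ill-posedness when the pressure has the wrong sign. For the physical vacuum problem with a fixed exponent we refer to \cite{CS,JM,IT}, and to \cite{Ma} for a Nash--Moser construction in spherical symmetry. The closest earlier works are those of Lindblad and Luo \cite{LL} and Disconzi and Luo \cite{DL}, which extend the classical incompressible limit \cite{KM} to free boundaries. They treat \emph{liquids}, whose density and sound speed stay positive on the boundary, so that the wave equation for the pressure does not degenerate. We are not aware of a published result that gives a lifespan uniform in $m$, or smooth convergence, for a gas with a physical vacuum boundary.

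\subsection*{Main challenges and ingredients of the proof}
The acoustic part of the linearized problem is, in simplified form, the wave equation
\[
s_{tt}=\e^{-1}h\Delta s+\nabla h\cdot\nabla s .
\]
For $\e>0$ it takes no boundary condition on $\Gamma$. At $\e=0$ it splits into $\Delta s=0$ in $\Omega$ and $s_{tt}=\nabla h\cdot\nabla s$ on $\Gamma$, which is the linear water wave equation. We need estimates that survive this change of type. There are two main ingredients.

\medskip

First, the operator on the right is symmetric with respect to the measure $\e h^{\e-1}dy$, which concentrates on $\Gamma$ as $\e\to0$. In suitable variables the whole singular part of the linearized system is skew-adjoint and \emph{independent of time}. All time derivatives can then be estimated uniformly in $\e$ and $\delta$.

\medskip

Second, for small $\e$ the degenerate elliptic operator is a regular perturbation of a \emph{nondegenerate Robin problem} in unweighted Sobolev spaces (Lemma~\ref{le:elliptic}). Two time derivatives can therefore be traded for one full space derivative, uniformly in $\e$. No separate estimates for tangential derivatives, curvature or vorticity are needed. A Nash--Moser iteration that starts from the limit flow then produces exact solutions. We leave the initial data free in this iteration, and so it selects well-prepared data by itself.

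\medskip

Several of the tools are known. The choice of unknowns is a form of Alinhac's good unknown \cite{Al} and is close to that of Lindblad \cite{Li}. For fixed $m$ the weighted energy is the one in \cite{JM,IT}. Recovering space derivatives from time derivatives by a higher order Hardy inequality is an idea of Coutand and Shkoller \cite{CS}. The iteration with an approximate inverse follows Moser \cite{Mo} and Zehnder \cite{Ze}.

\subsection*{Open questions}
The following cases are not covered by this paper.

\medskip

$\circ$ {\it External density:} In \cite{KPW} the congested zone may invade a medium of positive density. With inertia the interface is then a shock, and a different linear theory is needed.

\medskip

$\circ$ {\it Preparation of the data:} The order $K$ in Theorem~\ref{main}(c) is far from optimal. Data that are not well prepared carry fast sound waves, and we do not determine how small these must be for the solution to remain classical.

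\medskip

$\circ$ {\it Singular limit flows:} We say nothing about the time at which the limit boundary touches itself or \eqref{taylor} fails, or about later times.

\subsection*{Outline}
Section~\ref{sec:prelim} introduces the notion of solutions and the function spaces. Section~\ref{sec:linear} proves the uniform estimate for the linearized system (Theorem~\ref{th:linear}). Section~\ref{sec:convergence} carries out the iteration and deduces Theorem~\ref{main}. The appendix contains the calculus inequalities and the smoothing operators.

\section{Preliminaries}\label{sec:prelim}

From now on $\nabla$ and $\divo$ act in the Lagrangian variable $y\in\Omega$, and $(\nabla\eta)_{ij}=\partial_j\eta_i$. Constants $C$ may depend on the limit flow, on $\vecb$ and $f$, and on the number of derivatives involved. They never depend on $\e$, $\delta$, or the parameter $\lambda\geq1$ introduced below.

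\subsection{Notion of solutions and the initial data}

A pair $U=(\eta,q)$ is \emph{admissible} if $\eta_n=0$ on $\Sigma$. We use the same word for increments and time derivatives of such pairs. In the periodic case $\eta-\mathrm{id}$ is regarded as a function with values in $\R^n$. Set $\Lambda:=\log\det\nabla\eta+\e q$, and define $\Phi=(\Phi_1,\Phi_2)$ by
\begin{equation}\label{Phi}
\Phi_1(U):=\nabla\eta^T\big(\delta\eta_{tt}+(1-\delta)\eta_t-\vecb(\eta,t)\big)+\nabla(he^q),\qquad
\Phi_2(U):=\Lambda_t-f(\eta,t).
\end{equation}
Along particle paths the Eulerian divergence of $u$ equals $\partial_t\log\det\nabla\eta$, and $D_tp/p=q_t$. Hence \eqref{lagr} turns \eqref{fbp} into $\Phi(U)=0$.

\begin{definition}
A \emph{classical physical vacuum solution} is an admissible pair $U\in C^2(Q)$ with $\Phi(U)=0$ such that each $\eta(\cdot,t)$ is an embedding of $\cl\Omega$ that maps $\cl\Omega\setminus\Sigma$ into $D$.
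\end{definition}

The embedding property is automatic for admissible pairs that are $C^1$-close to $U_\infty$. For $\e>0$ the density $\rho=(\frac{m-1}mp)^\e$ vanishes on the free boundary, so its extension by zero solves \eqref{euler}, written in divergence form, in the sense of distributions.

\medskip

The initial data are $(\eta,\eta_t,q)(\cdot,0)$ if $\delta>0$, and $(\eta,q)(\cdot,0)$ if $\delta=0$. For $\e>0$ the equation $\Phi(U)=0$ can be solved for $q_t$ and for $\eta_{tt}$ (for $\eta_t$ if $\delta=0$). Sufficiently regular data therefore determine the formal time derivatives $U^{(j)}=(\eta^{(j)},q^{(j)})$ at $t=0$.

\begin{definition}\label{def:prepared}
A sequence of initial data is \emph{well prepared to order $K$} if the $U_m^{(j)}$, $0\le j\le K$, are admissible and bounded in $C^K(\cl\Omega)$ uniformly in $m$, and $\eta_m^{(0)}\to\mathrm{id}$, $\eta_m^{(1)}\to u_\infty(\cdot,0)$ uniformly.
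\end{definition}

\subsection{Anisotropic norms}

A space derivative will count as two time derivatives. For $\partial^\beta=\partial_t^j\partial_y^\alpha$ let $\wt\beta:=j+2|\alpha|$, and set
\[
[v]_{l,\lambda}:=\max_{\wt\beta\le l}\lambda^{-\wt\beta}\sup|\partial^\beta v|,\qquad |v|_l:=[v]_{l,1},
\]
where the derivatives involved are required to be continuous. By Leibniz's rule, $[vv']_{l,\lambda}\le C[v]_{l,\lambda}[v']_{l,\lambda}$. The operator $\Phi$ involves only derivatives with $\wt\beta\le3$. We say that $v$ is \emph{flat to order $l$} if $\partial_t^jv(\cdot,0)=0$ for $j\le l$. Such a function can be extended by zero to $t<0$ without changing $[v]_{l,\lambda}$.

\subsection{Weighted spaces}

For $\e>0$ consider the measures
\[
d\mu:=h^\e\,dy,\qquad d\sigma:=\e h^{\e-1}\,dy
\]
on $\Omega$, with $L^2$ norms $\|\cdot\|_\mu$ and $\|\cdot\|_\sigma$. Let $\V$ be the completion of $C^\infty(\cl\Omega)$ for $\|s\|_\V^2:=\|s\|_\sigma^2+\|\nabla s\|_\mu^2$. We also use unweighted spaces with an exponent slightly below two:
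\[
\gamma:=\frac{2n}{n+1},\qquad W^l:=W^{l,\gamma}(\Omega).
\]
Let $\chi$ be a cutoff equal to one near $\Gamma$, supported away from $\Sigma$ and from the critical points of $h$. Then $X:=-\chi\nabla h/|\nabla h|^2$ and $\zeta:=(1-\chi)/h$ are smooth, and
\begin{equation}\label{unity}
h\zeta-X\cdot\nabla h=1 .
\end{equation}

\begin{lemma}\label{le:spaces}
The following holds for all sufficiently small $\e>0$.
\begin{itemize}
\item[(a)] $\int|v|\,d\sigma\le C\|v\|_{W^{1,1}(\Omega)}$ and $\sigma(\Omega)\ge1/C$.
\item[(b)] $\|v\|_{L^\gamma}\le C\|v\|_\mu$ and $\|s\|_{W^1}\le C\|s\|_\V$.
\item[(c)] $W^1\subset L^2(\mu)$ and $W^2\subset\V$.
\item[(d)] If $l\geq1$ and $v=0$ on $\Gamma$, then $\|v/h\|_{W^{l-1}}\le C\|v\|_{W^l}$ and $\|v/h\|_{C^{l-1}}\le C\|v\|_{C^l}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{unity}, $\e h^{\e-1}=\e\zeta h^\e-X\cdot\nabla(h^\e)$. An integration by parts gives, for Lipschitz $v$,
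\[
\int v\,d\sigma=\int\big(\e\zeta v+\divo(vX)\big)\,d\mu .
\]
Applied to $|v|$, this yields the first part of (a) by density. Applied to $v=1$, it shows that $\sigma(\Omega)\to\int_\Gamma|\nabla h|^{-1}>0$ as $\e\to0$.

Since $\gamma/(2-\gamma)=n$ and $\int h^{-n\e}\,dy\le C$ for $\e\le\frac1{2n}$, the first part of (b) is H\"older's inequality. For the second, let $\bar s$ be the Lebesgue average of $s$. Poincar\'e's inequality gives $\|s-\bar s\|_{W^1}\le C\|\nabla s\|_\mu$, and then (a) gives $|\bar s|\le C\int(|s|+|s-\bar s|)\,d\sigma\le C\|s\|_\V$.

Sobolev's inequality gives $W^1\subset L^2$ and $W^2\subset H^1$. Part (a) applied to $s^2$ gives $H^1\subset\V$. This proves (c).

Near $\Gamma$ choose coordinates in which $h=y_n$. Then $v/h=\int_0^1\partial_nv(y',\tau y_n)\,d\tau$, and (d) follows from Minkowski's inequality because $\tau^{-1/\gamma}$ is integrable.
\end{proof}

\section{The linearized problem and a uniform estimate}\label{sec:linear}

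The main result of this section is Theorem~\ref{th:linear}, which solves the linearized equations with bounds independent of $\e$ and $\delta$. We state it in Section~\ref{sec:system}. Time derivatives are estimated in Section~\ref{sec:time}, the elliptic estimate is proved in Section~\ref{sec:elliptic}, and the two are combined in Section~\ref{sec:proof}.

\subsection{The linearized system}\label{sec:system}

To a pair $U$ we associate the coefficients $\mathbf c(U)=(A,B,a,c)$, where
\[
A:=e^\Lambda(\nabla\eta^T\nabla\eta)^{-1},\qquad B:=2\nabla\eta^{-1}\nabla\eta_t-\Lambda_tI,\qquad a:=e^{\Lambda-q},\qquad c:=-aq_t .
\]
Let $\mathbf c_\infty=(A_\infty,B_\infty,a_\infty,c_\infty)$ be their value for $U=U_\infty$ and $\e=0$.

\begin{lemma}\label{le:linearization}
Given a vector field $\Xi$ and a function $\theta$, let $Z:=(\nabla\eta\,\Xi,\ \theta+\Xi\cdot\nabla q)$ and
\[
w:=e^\Lambda\Xi_t,\qquad z:=e^\Lambda\theta_t,\qquad s:=e^q(h\theta-\Xi\cdot\nabla h).
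\]
Then $as_t+cs=hz-w\cdot\nabla h$, and
\begin{align*}
D\Phi_1(U)Z&=A^{-1}\big(\delta w_t+(1-\delta)w+\delta Bw+A\nabla s\big)+\mathcal L_\Xi\Phi_1(U),\\
D\Phi_2(U)Z&=e^{-\Lambda}(\divo w+\e z)+\Xi\cdot\nabla\Phi_2(U),
\end{align*}
where $\mathcal L_\Xi\omega:=(\Xi\cdot\nabla)\omega+\nabla\Xi^T\omega$.
\end{lemma}

\begin{proof}
The first identity holds because $as_t+cs=e^\Lambda(e^{-q}s)_t$. Let $Y:=\delta\eta_{tt}+(1-\delta)\eta_t-\vecb(\eta,t)$. The variation of $\eta$ is $(\Xi\cdot\nabla)\eta$, so that of $Y$ is
\[
(\Xi\cdot\nabla)Y+\nabla\eta\big(\delta\Xi_{tt}+(1-\delta)\Xi_t\big)+2\delta\nabla\eta_t\,\Xi_t .
\]
Hence the variation of $\nabla\eta^TY$ is
\[
\mathcal L_\Xi(\nabla\eta^TY)+\nabla\eta^T\nabla\eta\big(\delta\Xi_{tt}+(1-\delta)\Xi_t+2\delta\nabla\eta^{-1}\nabla\eta_t\,\Xi_t\big).
\]
The variation of $he^q$ is $\Xi\cdot\nabla(he^q)+s$, whose gradient is $\mathcal L_\Xi\nabla(he^q)+\nabla s$. Since $e^\Lambda\Xi_{tt}=w_t-\Lambda_tw$, the formula for $D\Phi_1$ follows.

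The variations of $\Lambda$ and of $f(\eta,t)$ are $\divo\Xi+\e\theta+\Xi\cdot\nabla\Lambda$ and $\Xi\cdot\nabla(f(\eta,t))$. Therefore $D\Phi_2(U)Z=\divo\Xi_t+\Xi_t\cdot\nabla\Lambda+\e\theta_t+\Xi\cdot\nabla\Phi_2(U)$, as claimed.
\end{proof}

The terms that contain $\Phi(U)$ will be quadratic errors in the iteration. Dropping them, we arrive at the system
\begin{equation}\label{linear}
\left\{\begin{aligned}
\delta w_t+(1-\delta)w+\delta Bw+A\nabla s&=G,\\
\divo w+\e z&=g,\\
as_t+cs&=hz-w\cdot\nabla h,
\end{aligned}\right.\qquad w_n=0\ \hbox{ on }\Sigma .
\end{equation}
In the rest of this section $\mathbf c=(A,B,a,c)$ are arbitrary coefficients, with $A$ symmetric, such that
\begin{equation}\label{coeff}
|\partial^\beta(\mathbf c-\mathbf c_\infty)|\le\iota\,\lambda^{(\wt\beta-2)_+}\qquad\hbox{ for }\wt\beta\le K .
\end{equation}

\begin{theorem}[Uniform estimate]\label{th:linear}
There is an integer $r=r(n)$ such that for every $K\geq r+5$ there are $\iota,\e_0,C>0$ with the following property. Let $\e\in[0,\e_0]$, $\delta\in[0,1]$, $\lambda\ge1$, and assume \eqref{coeff}. Then for any $(G,g)$ with $[(G,g)]_{K,\lambda}<\infty$, the system \eqref{linear} has a solution in $Q$ with
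\[
[(w,s,z)]_{K-r,\lambda}\le C\lambda^r\,[(G,g)]_{K,\lambda}.
\]
If $(G,g)$ is flat to order $K$, the solution can be chosen flat to order $K-r$.
\end{theorem}

The theorem imposes no initial condition. For general sources, zero data at $t=0$ would generate fast oscillations. We avoid them by switching the sources on smoothly before time zero.

\subsection{Estimates on the time derivatives}\label{sec:time}

Extend $\mathbf c_\infty$ smoothly to a time interval $I:=[-\tau,T]$, $\tau>0$, on which $A_\infty$ and $a_\infty$ stay positive. In Lemmas~\ref{le:time}--\ref{le:space} we assume that \eqref{coeff} holds on $\cl\Omega\times I$, that $\iota$ and $\e>0$ are small depending on $K$, and that $\delta>0$. We write $w_j:=\partial_t^jw$, $s_j:=\partial_t^js$ and $P:=\delta\partial_t+1-\delta$.

It is convenient to take $g=0$ and to add a source $E$ to the right side of the third equation in \eqref{linear}. After eliminating $z$, that equation reads $\e h^{\e-1}(as_t+cs-E)=-\divo(h^\e w)$. The weak form of the system is thus
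\begin{equation}\label{weak}
Pw+\delta Bw+A\nabla s=G,\qquad \int(as_t+cs-E)\varphi\,d\sigma=\int w\cdot\nabla\varphi\,d\mu\quad\hbox{ for all }\varphi\in\V .
\end{equation}

\begin{lemma}\label{le:time}
Suppose that $[(G,E)]_{K,\lambda}\le1$ on $\cl\Omega\times I$, and that $G$ and $E$ vanish for $t\le t_0$, where $t_0>-\tau$. Then \eqref{weak} has a solution $(w,s)\in C^{K-3}(I;L^2(\mu)\times\V)$ that vanishes for $t\le t_0$ and satisfies
\[
\|w_j\|_\mu+\|s_j\|_\V\le C\lambda^{j+2}\qquad\hbox{ on } I,\quad j\le K-3 .
\]
\end{lemma}

\begin{proof}
We first restrict $s$ and $\varphi$ to a finite-dimensional subspace $\V'$ of $\V$. Then \eqref{weak} is a linear ordinary differential equation in $L^2(\mu)\times\V'$, which we solve with zero data at $-\tau$. Let $M:=A^{-1}$ and
\[
e_j:=\delta\int Mw_j\cdot w_j\,d\mu+\int as_j^2\,d\sigma,\qquad j\le K .
\]
Multiply the first equation by $M$, apply $\partial_t^j$, and take the product with $w_j$ in $L^2(\mu)$. Apply $\partial_t^j$ to the second equation and take $\varphi=s_j$. Since $\mu$ and $\sigma$ do not depend on time, the terms $\int\nabla s_j\cdot w_j\,d\mu$ cancel when we add the results.

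By \eqref{coeff}, the $l$-th time derivatives of $M$, $MB$, $a$ and $c$ are $O(\lambda^{l-1})$ for $l\geq1$. The terms $\delta M_tw_j$, $\delta MBw_j$, $a_ts_j$ and $cs_j$ contribute at most $Ce_j$. Every other commutator contains $w_i$ or $s_i$ with $i<j$, multiplied by $O(\lambda^{j-i})$. The sources are $O(\lambda^j)$ in the relevant norms because $\mu(\Omega)+\sigma(\Omega)\le C$. We obtain
\[
\frac12e_j'+(1-\delta)\int Mw_j\cdot w_j\,d\mu\le Ce_j+C\big(\|w_j\|_\mu+\|s_j\|_\sigma\big)\Big(\lambda^j+\sum_{i<j}\lambda^{j-i}\big(\|w_i\|_\mu+\|s_i\|_\sigma\big)\Big).
\]
Note that $\|w_j\|_\mu^2\le Ce_j+(1-\delta)\|w_j\|_\mu^2$. Young's and Gronwall's inequalities therefore give, by induction on $j$,
\[
\sup_I\|s_j\|^2_\sigma+\int_I\|w_j\|_\mu^2\,dt\le C\lambda^{2j},\qquad j\le K .
\]
Integrating $w_{j+1}$ in time gives $\|w_j\|_\mu\le C\lambda^{j+1}$ for $j\le K-1$. The first equation then gives $\|\nabla s_j\|_\mu\le C\lambda^{j+2}$ for $j\le K-2$. We conclude by taking a weak-$*$ limit along an increasing sequence of subspaces with dense union.
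\end{proof}

\subsection{The degenerate elliptic problem}\label{sec:elliptic}

For $k\geq1$ and functions of $y$ alone, let
\[
\|v\|_k:=\sum_{l=1}^k\lambda^{-2(l-1)}\|v\|_{W^l},\qquad \|v\|_k':=\sum_{l=1}^k\lambda^{-2(l-1)}\|v\|_{W^{l+1}} .
\]
Then $\|\nabla v\|_k\le C\|v\|'_k$ and
\begin{equation}\label{shift}
\|v\|_{k+1}=\|v\|_{W^1}+\lambda^{-2}\|v\|_k' .
\end{equation}
By \eqref{coeff} and Leibniz's rule, at each fixed time and for $j+2k\le K$,
\begin{equation}\label{product}
\|(\mathbf c-\mathbf c_\infty)v\|_k\le C\iota\|v\|_k,\qquad \|(\partial_t^j\mathbf c)\,v\|_k\le C\lambda^j\|v\|_k .
\end{equation}

We use the following case of the $L^\gamma$ theory of regular elliptic boundary value problems (\cite{ADN}, \cite[Chapter 2]{Gr}). For $l\geq1$, $\phi\in W^{l-1}$ and $H,\psi\in W^l$, the problem
\begin{equation}\label{robin}
\divo J=\phi\ \hbox{ in }\Omega,\qquad J\cdot\nabla h=s-\psi\ \hbox{ on }\Gamma,\qquad J_n=0\ \hbox{ on }\Sigma,\qquad J:=A_\infty\nabla s-H,
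\end{equation}
has a unique solution $s\in W^{l+1}$, and
\begin{equation}\label{adn}
\|s\|_{W^{l+1}}\le C\big(\|\phi\|_{W^{l-1}}+\|H\|_{W^l}+\|\psi\|_{W^l}\big)
\end{equation}
uniformly for $t\in I$. Indeed, $\nabla h=-|\nabla h|\nu$ on $\Gamma$. Thus \eqref{robin} has smooth coefficients, a coercive Robin condition on $\Gamma$, and a conormal condition on the disjoint component $\Sigma$.

\begin{lemma}\label{le:elliptic}
Fix $t\in I$ and $1\le k\le K/2$. For $H\in L^2(\mu)$ and $\psi\in L^2(\sigma)$, let $s=\mathcal S_t(H,\psi)\in\V$ be the Lax--Milgram solution of
\begin{equation}\label{ell}
\int(A\nabla s-H)\cdot\nabla\varphi\,d\mu+\int(s-\psi)\varphi\,d\sigma=0\qquad\hbox{ for all }\varphi\in\V .
\end{equation}
If in addition $H,\psi\in W^k$, then $s\in W^{k+1}$ and $\|s\|_k'\le C(\|H\|_k+\|\psi\|_k)$.
\end{lemma}

\begin{proof}
With $J=A\nabla s-H$, the strong form of \eqref{ell} is
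\begin{equation}\label{strong}
\divo J=\e z,\qquad hz=s-\psi-J\cdot\nabla h,\qquad J_n=0\ \hbox{ on }\Sigma .
\end{equation}
We solve it by a fixed point argument. Given $(s,z)\in W^{k+1}\times W^{k-1}$, let $\tilde s$ and $\tilde J$ solve \eqref{robin} with $\phi=\e z$ and with $H-(A-A_\infty)\nabla s$ in place of $H$. Set
\[
\tilde z:=\frac{\tilde s-\psi-\tilde J\cdot\nabla h}{h}.
\]
The Robin condition says precisely that the numerator vanishes on $\Gamma$. Hence \eqref{adn} and Lemma~\ref{le:spaces}(d) give, for $1\le l\le k$,
\[
\|\tilde s\|_{W^{l+1}}+\|\tilde z\|_{W^{l-1}}\le C\big(\e\|z\|_{W^{l-1}}+\|(A-A_\infty)\nabla s\|_{W^l}+\|H\|_{W^l}+\|\psi\|_{W^l}\big).
\]
Multiply by $\lambda^{-2(l-1)}$ and sum over $l$. By \eqref{product}, the affine map $(s,z)\mapsto(\tilde s,\tilde z)$ has Lipschitz constant at most $C(\e+\iota)\le\frac12$ in the resulting norm. Its fixed point solves \eqref{strong} and satisfies the asserted estimate.

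It remains to identify the fixed point with $\mathcal S_t(H,\psi)$. By Lemma~\ref{le:spaces}(c), $s\in\V$ and $J\in L^2(\mu)$. By Lemma~\ref{le:spaces}(a), $h^\e J\in W^{1,1}(\Omega)$, and its normal trace vanishes on $\partial\Omega$. Finally, \eqref{strong} gives $\divo(h^\e J)=\e h^{\e-1}(s-\psi)$. Thus \eqref{ell} holds for smooth $\varphi$, and by density for all $\varphi\in\V$.
\end{proof}

\subsection{Proof of the uniform estimate}\label{sec:proof}

\begin{lemma}\label{le:space}
The solution given by Lemma~\ref{le:time} satisfies
\[
\|w_j\|_{W^k}+\|s_j\|_{W^{k+1}}\le C\lambda^{j+2k+2}\qquad\hbox{ on }I,\quad k\geq1,\quad j+2k\le K-3 .
\]
\end{lemma}

\begin{proof}
Apply $\partial_t^jP$ to the second equation in \eqref{weak}, and substitute $Pw$ from the first. We find that
\begin{equation}\label{reduced}
s_j=\mathcal S_t(H_j-\delta Bw_j,\psi_j),\qquad Pw_j=H_j-\delta Bw_j-A\nabla s_j,
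\end{equation}
where
\[
H_j:=\partial_t^jG-\sum_{i<j}\binom ji\big(\partial_t^{j-i}A\,\nabla s_i+\delta\,\partial_t^{j-i}B\,w_i\big),\qquad
\psi_j:=s_j-\partial_t^jP(as_t+cs-E).
\]
We prove by induction on $k$ that
\begin{equation}\label{outer}
\|s_j\|_k\le C\lambda^{j+2}\qquad\hbox{ for }j+2k\le K-1 .
\end{equation}
For $k=1$ this follows from Lemma~\ref{le:time} and Lemma~\ref{le:spaces}(b). Assuming it for some $k$, we claim that
\begin{equation}\label{inner}
\|w_j\|_k+\|s_j\|_k'\le C\lambda^{j+4}\qquad\hbox{ for }j+2k\le K-3 .
\end{equation}
In view of \eqref{shift}, the claim gives \eqref{outer} for $k+1$. It also gives the lemma.

\medskip

We prove \eqref{inner} by induction on $j$. The function $\psi_j$ involves only $s_i$ with $i\le j+2$, and $H_j$ involves only $w_i$ and $\nabla s_i$ with $i<j$. So \eqref{product} and the two induction hypotheses give
\[
\|H_j\|_k+\|\psi_j\|_k\le C\lambda^{j+4}.
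\]
Let $\mathcal Q_t(H,\psi):=H-A\nabla\mathcal S_t(H,\psi)$. By \eqref{reduced}, $w_j$ solves the Volterra equation
\[
w_j(t)=\int_{-\tau}^te^{-\frac{1-\delta}\delta(t-t')}\Big(\frac1\delta\mathcal Q_{t'}(H_j,\psi_j)-\mathcal Q_{t'}(Bw_j,0)\Big)dt' .
\]
The operator $\mathcal Q_t(B\,\cdot,0)$ is bounded on $L^2(\mu)$. By Lemma~\ref{le:elliptic} it is also bounded on $(W^k,\|\cdot\|_k)$, with norm at most $C$. Hence the Picard iterates converge in both spaces, and their limit is $w_j$ by uniqueness in $L^2(\mu)$. Moreover,
\[
\int_{-\tau}^t\frac1\delta e^{-\frac{1-\delta}\delta(t-t')}\,dt'\le\min\Big(\frac{T+\tau}\delta,\frac1{1-\delta}\Big)\le C .
\]
Gronwall's inequality now gives $\|w_j\|_k\le C\lambda^{j+4}$. The bound on $\|s_j\|_k'$ follows from \eqref{reduced} and Lemma~\ref{le:elliptic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:linear}]
Normalize $[(G,g)]_{K,\lambda}\le1$, and suppose first that $\e,\delta>0$. Extend $\mathbf c-\mathbf c_\infty$, $G$ and $g$ to $I$ by a reflection of order $K$ in time, with $\tau$ small. This changes the supremum of each derivative by at most a constant factor. Multiply $G$ and $g$ by a fixed cutoff that equals one on $[0,T]$ and vanishes near $-\tau$. In the flat case, extend $G$ and $g$ by zero instead.

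At each time solve $\Delta\phi=g$ in $\Omega$, with $\phi=0$ on $\Gamma$ and $\partial_n\phi=0$ on $\Sigma$. Elliptic regularity gives $\|\nabla\partial_t^j\phi\|_{C^l}\le C\|\partial_t^jg\|_{C^l}$. Subtracting $\nabla\phi$ from $w$ reduces the system to the case $g=0$, with the sources
\[
G-(P+\delta B)\nabla\phi\qquad\hbox{ and }\qquad E:=-\nabla\phi\cdot\nabla h .
\]
Their norms $[\,\cdot\,]_{K-1,\lambda}$ are at most $C\lambda$. We apply Lemmas~\ref{le:time} and~\ref{le:space} with $K-1$ in place of $K$. Since $W^n\subset C(\cl\Omega)$, we obtain a solution of \eqref{weak} with $[(w,s)]_{K-r_0,\lambda}\le C\lambda^{r_0}$, where $r_0$ depends only on $n$. In the flat case it vanishes for $t\le0$.

Set $z:=-\e^{-1}\divo w$. Compactly supported test functions in \eqref{weak} give
\[
hz=as_t+cs-E+w\cdot\nabla h,
\]
and general test functions then give $w_n=0$ on $\Sigma$. Since $z$ is continuous up to the boundary, the right side vanishes on $\Gamma$. So Lemma~\ref{le:spaces}(d) bounds $z$ independently of $\e$, at the cost of increasing $r_0$ by three.

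The cases $\e=0$ and $\delta=0$ follow from the Arzel\`a--Ascoli theorem, with the coefficients and the sources held fixed and with two more orders lost.
\end{proof}

\section{Convergence of \texorpdfstring{$\rho_m$, $u_m$ and $p_m$ as $m\to\infty$}{the flows}}\label{sec:convergence}

We first show that every approximate solution near the limit flow is close to an exact one, uniformly in $\e$ and $\delta$. The parts of Theorem~\ref{main} then correspond to three choices of the approximate solution.

\subsection{Correction of approximate solutions}

\begin{lemma}\label{le:inverse}
For $K\geq r+5$ there is $\iota_1>0$ with the following property. Let $0\le\e\le\iota_1$, $\delta\in[0,1]$, $\lambda\geq1$, and let $U$ be admissible with
\begin{equation}\label{near}
|\partial^\beta(U-U_\infty)|\le\iota_1\lambda^{(\wt\beta-5)_+}\qquad\hbox{ for }\wt\beta\le K+3 .
\end{equation}
Then for every $R=(R_1,R_2)$ there is an admissible increment $Z$ with
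\[
[Z]_{K-r,\lambda}\le C\lambda^r[R]_{K,\lambda},\qquad |D\Phi(U)Z-R|_0\le C\lambda^{r+2}[R]_{K,\lambda}\,|\Phi(U)|_2 .
\]
If $R$ is flat to order $K$, then $Z$ can be chosen flat to order $K-r$.
\end{lemma}

\begin{proof}
The coefficients $\mathbf c(U)$ are smooth functions of $\e$ and of the derivatives of $U$ with $\wt\beta\le3$. Since $\sum_i(l_i-2)_+\le(\sum_il_i-2)_+$, the chain rule shows that \eqref{near} implies \eqref{coeff} with $\iota=C\iota_1$. Let $(w,s,z)$ be given by Theorem~\ref{th:linear} for $G=AR_1$ and $g=e^\Lambda R_2$. With $s^0:=(e^{-q}s)(\cdot,0)$, define
\[
\Xi:=s^0X+\int_0^te^{-\Lambda}w\,dt',\qquad \theta:=s^0\zeta+\int_0^te^{-\Lambda}z\,dt' .
\]
The identity $h\theta-\Xi\cdot\nabla h=e^{-q}s$ holds at $t=0$ by \eqref{unity}, and then for all $t$ by the third equation in \eqref{linear}. Hence Lemma~\ref{le:linearization} applies to $Z:=(\nabla\eta\,\Xi,\theta+\Xi\cdot\nabla q)$. It gives
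\[
|D\Phi(U)Z-R|_0\le C|\Xi|_2\,|\Phi(U)|_2 ,
\]
and both estimates follow. On $\Sigma$ we have $\eta_n=0$ and $\Xi_n=0$, so $(\Xi\cdot\nabla)\eta_n=0$ and $Z$ is admissible. In the flat case $s^0=0$, so $Z$ is flat.
\end{proof}

\begin{proposition}\label{pr:correction}
For every $k\ge4$ there are $K$, $\kappa_0>0$ and $C$ with the following property. Let $0\le\e\le\kappa_0$, $\delta\in[0,1]$, and let $U_0$ be admissible with
\[
|U_0-U_\infty|_{K+3}\le\kappa_0,\qquad \kappa:=|\Phi(U_0)|_K\le\kappa_0 .
\]
Then there is an admissible $U$ with $\Phi(U)=0$ and $|U-U_0|_k\le C\kappa$. If $\Phi(U_0)$ is flat to order $K$, then $U$ can be chosen so that $U-U_0$ is flat to order $k$.
\end{proposition}

\begin{proof}
Set
\[
L:=4r+14+k,\qquad K:=4L,\qquad \lambda_{i+1}:=\lambda_i^{3/2},\qquad \omega:=\kappa\lambda_0^L .
\]
We will first choose $\lambda_0\geq2$ large, and then $\kappa_0$ so small that $\omega$ is small. Until the last paragraph the constants $C$ do not depend on $\lambda_0$. We construct admissible $U_i$, with residuals $R_i:=\Phi(U_i)$, such that
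\begin{gather}
|R_i|_0\le\omega\lambda_i^{-L},\qquad |U_i-U_0|_{K+3}\le\omega\lambda_i^{K-L},\label{induct}\\
|U_{i+1}-U_i|_l\le C\omega\lambda_i^{l+3r+6-L}\qquad\hbox{ for }l\le K+3 .\label{step}
\end{gather}
For $i=0$, \eqref{induct} holds by the choice of $\omega$. Suppose that \eqref{induct} holds for $i$ and that \eqref{step} holds for all smaller indices.

\medskip

Since $L\geq3r+12$, summing \eqref{step} gives $|U_i-U_0|_l\le C\omega\lambda_i^{(l-5)_+}$. Thus $U_i$ satisfies \eqref{near} with $\lambda=\lambda_i$ when $\kappa_0$ is small. By Lemma~\ref{le:calculus}(b), $|R_i|_K\le C\omega\lambda_i^{K-L}$, and then by Lemma~\ref{le:calculus}(a),
\[
[R_i]_{K,\lambda_i}\le C\omega\lambda_i^{-L}.
\]
Let $Z$ be given by Lemma~\ref{le:inverse} for $U=U_i$ and $R=-R_i$, so that
\begin{equation}\label{Zbound}
|Z|_l\le C\omega\lambda_i^{l+r-L}\qquad\hbox{ for }l\le K-r .
\end{equation}
Set $U_{i+1}:=U_i+SZ$, where $S=S_{\lambda_{i+1}}$ is the smoothing operator of Lemma~\ref{le:smoothing}. For $l\le K-r$, the bound \eqref{Zbound} holds for $SZ$ as well. For $K-r<l\le K+3$ we have $|SZ|_l\le C\lambda_{i+1}^{r+4}|Z|_{K-r}$. Both bounds imply \eqref{step}. Summing \eqref{step}, we get
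\[
|U_{i+1}-U_0|_{K+3}\le C\omega\lambda_i^{K-L+3r+9}\le\omega\lambda_{i+1}^{K-L}
\]
for large $\lambda_0$, because $(K-L)/2>3r+9$.

\medskip

The new residual is
\[
R_{i+1}=\big(R_i+D\Phi(U_i)Z\big)+D\Phi(U_i)(SZ-Z)+O\big(|SZ|_3^2\big).
\]
By Lemma~\ref{le:inverse} the first term is at most $C\omega^2\lambda_i^{r+4-2L}$. By Lemma~\ref{le:smoothing} and \eqref{Zbound} the second is at most
\[
C\lambda_{i+1}^{-2L}|Z|_{2L+3}\le C\omega\lambda_i^{r+3-2L}.
\]
The third is at most $C\omega^2\lambda_i^{2r+6-2L}$. Since $\omega\le1$ and $L/2\geq2r+7$, the sum is at most $\omega\lambda_i^{-3L/2}=\omega\lambda_{i+1}^{-L}$ for large $\lambda_0$. This closes the induction.

\medskip

For $l=k$ the exponent in \eqref{step} is negative. So $U_i$ converges in $|\cdot|_k$ to an admissible $U$ with $\Phi(U)=0$ and $|U-U_0|_k\le C\omega=C\lambda_0^L\kappa$. In the flat case we use the flat versions of Lemmas~\ref{le:inverse} and~\ref{le:smoothing}. Then each $SZ$ vanishes to infinite order at $t=0$, so each $R_i$ remains flat to order $K$, and the last assertion follows.
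\end{proof}

\subsection{Rate of convergence and asymptotic expansion}

The norm $|\cdot|_{2k}$ controls that of $C^k(Q)$. In what follows we apply Proposition~\ref{pr:correction} with $2k$ in place of $k$, and $K$ denotes the corresponding integer.

\begin{corollary}\label{co:rate}
Parts (a) and (d) of Theorem~\ref{main} hold.
\end{corollary}

\begin{proof}
Take $U_0=U_\infty$. By \eqref{Phi},
\[
\Phi(U_\infty)=\big((\delta-\delta_\infty)\nabla\eta_\infty^T(\partial_t^2\eta_\infty-\partial_t\eta_\infty),\ \e\,\partial_tq_\infty\big),
\]
so $\kappa\le C(\e+|\delta-\delta_\infty|)$. Proposition~\ref{pr:correction} gives a classical solution $U_m$ and the $C^k$ estimate. The density satisfies
\[
|\rho_m\circ\eta_m-1|=\big|\big(\tfrac{m-1}mhe^{q_m}\big)^\e-1\big|\le C\e(1+|\log h|),
\]
and $\log h$ is integrable. The symmetric difference of $\eta_m(\Omega,t)$ and $\Omega_t$ has measure at most $C|\eta_m-\eta_\infty|_0$. This proves (a).

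For (d), let $\Psi(\eta):=\tr(\nabla\eta^{-1}\nabla\eta_t)-f(\eta,t)$, so that $\Psi(\eta_\infty)=0$. If $U_m$ are classical solutions that converge to $U_\infty$ in $C^2(Q)$, then
\[
\e\,|\partial_tq_m|_0=|\Psi(\eta_m)-\Psi(\eta_\infty)|_0\le C\|\eta_m-\eta_\infty\|_{C^2(Q)} .
\]
Since $\partial_tq_m\to(D_tp_\infty/p_\infty)\circ\eta_\infty$, the right side can be $o(\e)$ only if $D_tp_\infty\equiv0$.
\end{proof}

\begin{corollary}\label{co:expansion}
Part (b) of Theorem~\ref{main} holds.
\end{corollary}

\begin{proof}
Write $\Phi^\e$ to display the dependence on $\e$. Suppose that admissible $Z_1,\dots,Z_{j-1}$ have been found such that
\[
\Phi^\e\Big(U_\infty+\sum_{i<j}\e^iZ_i\Big)=\e^jR_j+O(\e^{j+1}).
\]
For $j=1$ this holds with $R_1=(0,\partial_tq_\infty)$. Since $\Phi^0(U_\infty)=0$, Lemma~\ref{le:inverse} with $\e=0$, $U=U_\infty$ and $\lambda=1$ gives an exact solution of $D\Phi^0(U_\infty)Z_j=-R_j$. Adding $\e^jZ_j$ removes the term of order $j$.

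For these parameters the lemma holds with any order of regularity, and each step costs $r+3$ orders. Starting from a sufficiently high order, we obtain $Z_1,\dots,Z_N$ with finite norms $|\cdot|_{K+3}$ such that $U_0:=U_\infty+\sum_{j\le N}\e^jZ_j$ satisfies $|\Phi^\e(U_0)|_K\le C\e^{N+1}$. Proposition~\ref{pr:correction} completes the proof.
\end{proof}

\subsection{Uniform lifespan for well-prepared data}

\begin{corollary}\label{co:cauchy}
Part (c) of Theorem~\ref{main} holds for data that are well prepared to order $K+5$.
\end{corollary}

\begin{proof}
We first claim that
\begin{equation}\label{jets}
U_m^{(j)}\to\partial_t^jU_\infty(\cdot,0)\quad\hbox{ in }C^{K+3}(\cl\Omega),\qquad j\le K+2 .
\end{equation}
By compactness it is enough to identify the limits $U^{(j)}$ along a subsequence. They are admissible. Because $\e q_m^{(j)}\to0$, they satisfy the relations $\partial_t^j\Phi^0=0$ at $t=0$ for $j\le K+3$, as do the derivatives of $U_\infty$. Let $\xi_j$ and $\pi_j$ be the differences between the two families in the $j$-th time derivatives of $\eta$ and of $he^q$, respectively. By assumption $\xi_0=\xi_1=0$.

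Let $\delta>0$ and $j\le K+2$, and suppose that $\xi_i=0$ for $i\le j+1$. Since $\eta^{(0)}=\mathrm{id}$, the relations for $\partial_t^j\Phi^0_1$ and $\partial_t^{j+1}\Phi^0_2$ give
\[
\delta\xi_{j+2}+\nabla\pi_j=0,\qquad\divo\xi_{j+2}=0 .
\]
Thus $\pi_j$ is harmonic, vanishes on $\Gamma$, and satisfies $\partial_n\pi_j=0$ on $\Sigma$. Hence $\pi_j=0$ and $\xi_{j+2}=0$. For $\delta=0$ the same induction works with $\xi_{j+1}$ in place of $\delta\xi_{j+2}$. The time derivatives of $he^q$ determine those of $q$, so \eqref{jets} follows.

\medskip

Now set
\[
U_0:=U_\infty+\sum_{j\le K+2}\frac{t^j}{j!}\big(U_m^{(j)}-\partial_t^jU_\infty(\cdot,0)\big).
\]
This pair is admissible and takes the given initial data. By the definition of the $U_m^{(j)}$, the residual $\Phi(U_0)$ is flat to order $K$. By \eqref{jets}, $|U_0-U_\infty|_{K+3}\to0$, and so $|\Phi(U_0)|_K\to0$. For large $m$, the flat case of Proposition~\ref{pr:correction} gives a solution $U_m$ on $[0,T]$ with the same initial data, and $U_m\to U_\infty$ in $C^k(Q)$.
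\end{proof}

\appendix

\section{Calculus inequalities and smoothing operators}

\begin{lemma}\label{le:calculus}
Let $K$ be even.
\begin{itemize}
\item[(a)] $[v]_{K,\lambda}\le C(|v|_0+\lambda^{-K}|v|_K)$ for all $\lambda\geq1$.
\item[(b)] If $\e$, $|U_0-U_\infty|_{K+3}$, $|U-U_0|_3$ and $|Z|_3$ are sufficiently small, then
\begin{gather*}
|\Phi(U)-\Phi(U_0)|_K\le C|U-U_0|_{K+3},\\
|D\Phi(U)Z|_0\le C|Z|_3,\qquad|\Phi(U+Z)-\Phi(U)-D\Phi(U)Z|_0\le C|Z|_3^2 .
\end{gather*}
\end{itemize}
\end{lemma}

\begin{proof}
The Landau--Kolmogorov inequality in $y$, between the orders $0$ and $K/2$, bounds $\lambda^{-2|\alpha|}|\partial_y^\alpha v|_0$ by the right side of (a). The same inequality in $t$, applied to $\partial_y^\alpha v$ between the orders $0$ and $K-2|\alpha|$, then gives (a). Taking $\lambda^K=|v|_K/|v|_0$ we get
\begin{equation}\label{interp}
|\partial^\beta v|_0\le C|v|_0^{1-\wt\beta/K}|v|_K^{\wt\beta/K}.
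\end{equation}

The operator $\Phi$ is a smooth function of $(y,t,\e,\delta)$ and of the derivatives of $U$ with $\wt\beta\le3$. So the last two estimates in (b) are Taylor's formula. For the first, let $v$ be the vector of these derivatives of $U-U_0$. Each derivative of $\Phi(U)-\Phi(U_0)$ with $\wt\beta\le K$ is bounded by a sum of nonempty products $C\prod_i|\partial^{\beta_i}v|$ with $\sum_i\wt{\beta_i}\le K$. Since $|v|_0\le1$, \eqref{interp} bounds each product by $C|v|_K$.
\end{proof}

\begin{lemma}\label{le:smoothing}
For $\lambda\geq1$ there are linear operators $S_\lambda$ that map admissible increments to smooth admissible increments and satisfy
\[
|S_\lambda Z|_l\le C|Z|_l,\qquad |S_\lambda Z|_{l+j}\le C\lambda^{j+1}|Z|_l,\qquad |S_\lambda Z-Z|_l\le C\lambda^{-2i}|Z|_{l+2i}
\]
whenever $j\le K$ and $l+2i\le K$. There is a second family, with the same bounds for increments that are flat to the order appearing on the right, whose values vanish to infinite order at $t=0$.
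\end{lemma}

\begin{proof}
Extend $Z$ in $y$ by a fixed extension operator that is bounded on $C^l(\cl\Omega)$ for $l\le K$. Extend it to $t<0$ by reflection and a cutoff, or by zero for the second family. Convolve with $\lambda^{2n+1}\phi_0(\lambda t)\phi_1(\lambda^2y)$. Here $\phi_0\in C_c^\infty(0,1)$ and $\phi_1\in C_c^\infty(\R^n)$ have integral one and vanishing moments of orders $1,\dots,K$.

The first estimate is immediate. For the second, a derivative with $l<\wt\beta\le l+j$ splits into one of weight $l$ or $l-1$, which we put on $Z$, and one of weight at most $j+1$, which we put on the kernel. The third follows from Taylor's formula, of order $2i$ in $t$ and of order $i$ in $y$. Since $\phi_0$ is supported in $t>0$, functions that vanish for $t\le0$ keep this property.

Finally, if $\Sigma\neq\emptyset$, subtract from the $n$-th component of the result its value at $(y',0,t)$. This operation is bounded in every norm $|\cdot|_l$, restores admissibility, and leaves admissible increments unchanged. It therefore preserves the three estimates.
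\end{proof}

\end{document}
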